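\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\usepackage[margin=3cm]{geometry}

\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\bbE}{{\mathbb E}}
\newcommand{\bbP}{{\mathbb P}}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbI}{{\mathbb I}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fr}{{\mathfrak r}}
\newcommand{\ve}{{\varepsilon}}
\newcommand{\la}{{\lambda}}
\newcommand{\dl}{d_{\mathrm{lin}}}

\begin{document}
\title[The exact rate in the functional CLT]{The exact rate in the functional CLT for triangular arrays of independent random variables}
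\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to absolute constants, the L\'evy--Prokhorov distance between Brownian motion and the partial sum process of an arbitrary row of independent random variables, normalized by truncated moments. The distance has the order of the size of the largest summand plus the worst L\'evy distance in the one-dimensional CLT for linear functionals of the path of norm one. Thus the Cram\'er--Wold device loses only a constant factor in path space. We also express the distance through the Laplace transforms of the truncated summands. Nothing is assumed about moments, smoothness or the growth of the variance. The bounds of Borovkov, Koml\'os--Major--Tusn\'ady and Sakhanenko are optimal over classes of arrays, but leave a logarithmic gap for a given array. As applications we find the rate for every iid row and every weighted sum of random signs, and we show that the principle fails for exponentially $\alpha$-mixing arrays. The proof combines an induction on scales, performed for all exponential tilts at once, with a Lindeberg replacement on the level of paths.
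\end{abstract}

\maketitle

\section{Introduction}\label{Intro}

\subsection{Rates in the functional CLT}
Consider a triangular array of centered random variables whose $n$-th row sum has variance $\sigma_n^2$. Let $W_n$ be the partial sum process of that row, divided by $\sigma_n$ and run in the time scale of its variance, and let $B$ be a standard Brownian motion. The accuracy of the functional CLT is measured by the L\'evy--Prokhorov distance $d_P(W_n,B)$ with respect to the uniform norm.

Hafouta \cite{Haf} bounded this distance for $\alpha$-mixing arrays in terms of $\sigma_n$, however slowly $\sigma_n$ grows. For bounded functionals of contracting Markov chains he obtained $O(\sigma_n^{-1/2+\ve})$, which is almost what the Skorokhod embedding gives for independent summands. Upper bounds under other kinds of dependence can be found in \cite{BLW,GLP,FW}. In these works the independent case serves as the benchmark, and often as a step of the proof.

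The problem of the rate for independent arrays goes back to Prokhorov \cite{Pro}. Borovkov \cite{Bor} proved that $d_P(W_n,B)\le C\mathcal L_p^{1/(p+1)}$ for $2<p\le3$, where $\mathcal L_p$ is the Lyapunov fraction, and no better bound in terms of $\mathcal L_p$ is possible (see \cite{Arak}). For iid summands with an exponential moment, Koml\'os, Major and Tusn\'ady \cite{KMT} obtained the rate $n^{-1/2}\ln n$. Sakhanenko \cite{Sak84,Sak85} extended their construction to non-identically distributed summands. This gives Borovkov's bound for all $p>2$, and the rate $\sigma_n^{-1}\ln\sigma_n$ for uniformly bounded arrays. Versions with truncated moments appear in \cite{Sak06,Sak19}.

These bounds are sharp for the worst array in a class. They do not determine the rate of a given array. Let $\fm$ be the size of the largest normalized summand, in the sense of the Ky Fan metric. Then, with the normalization of Section \ref{Main}, continuity of $B$ and Sakhanenko's theorem give
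\begin{equation}\label{Gap}
c\,\fm\le d_P(W,B)\le C\,\fm\ln(2/\fm).
\end{equation}
Both ends occur: the first for Gaussian summands and the second for the simple random walk. Lower bounds beyond $\fm$ come from large deviations of increments, as in \cite{Bart,ER}. In the other direction, G\"otze and Zaitsev \cite{GZ} showed that the logarithmic error of \cite{KMT} can be reduced when the summands are smooth and almost Gaussian. As far as we know, no general upper and lower bounds of the same order have been found.

\subsection{The rate of a given array}
In this paper we close the gap in \eqref{Gap} for every row of independent variables. If $W$ is close to $B$ and $\sum|c_i|\le1$, then the real random variables $\sum c_iW(s_i)$ and $\sum c_iB(s_i)$ are close in the L\'evy metric $d_L$. We prove that this obvious obstruction and the size of the jumps are the only ones:
\begin{equation}\label{Head}
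d_P(W,B)\asymp \fm+\sup_{\sum|c_i|\le1}d_L\Big(\sum_ic_iW(s_i),\sum_ic_iB(s_i)\Big),
\end{equation}
with absolute constants (Theorem \ref{MainThm}). The supremum can be replaced by an explicit quantity built from the Laplace transforms of the truncated summands at real arguments. Thus \eqref{Head} gives a necessary and sufficient condition for any prescribed rate in the functional CLT.

For iid rows it is enough to test the partial sums $S_k$ themselves. For every law with mean zero and variance one, which may depend on $n$, we show that
$$
d_P(W_n,B)\asymp\fm+\sqrt{\frac{\ln n}{n}}+\max_{k\le n}d_L\big(S_k/\sqrt n,\,B(k/n)\big).
$$
For weighted sums of random signs we obtain a closed formula, which shows that the rate depends on the order of the weights. Finally, Example \ref{MixEx} shows that \eqref{Head} does not extend to the $\alpha$-mixing arrays of \cite{Haf}, even when the mixing is exponentially fast.

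\subsection{The method}
The dyadic construction of \cite{KMT,Sak84} pays an error of the size of a summand on each of logarithmically many scales, and we cannot afford this. We cut time into windows on which the variance is only logarithmically larger than the square of the permitted error. On a window we verify the inequalities of Strassen's theorem directly, by an induction with a bounded number of steps. Each step loses a multiplicative factor in probability. For small sets this factor is recovered from the Gaussian isoperimetric inequality, and for the other sets a coupling with a much larger failure probability suffices. The windows are then replaced by Brownian pieces one at a time, from right to left, and the error of each replacement is spread over the Brownian path already constructed.

The replacement is a pathwise form of Lindeberg's method. It uses F\"ollmer's drift \cite{Fol,Leh}, which was applied to the CLT in \cite{EMZ}. Sakhanenko's theorem is used once, in Lemma \ref{Low}. The results that we quote are collected in the appendix.

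\section{Preliminaries and main results}\label{Main}
All estimates concern a single row, so we omit its index. The letters $c,C$ denote positive absolute constants, and $x\asymp y$ means $cy\le x\le Cy$. The uniform norm of a path is denoted by $\|\cdot\|$.

\subsection{The normalization and three measures of the error}
Let $\xi_1,\dots,\xi_n$ be independent real random variables, and set
$$
\fm=\inf\{a>0:\ \bbP(\max_j|\xi_j|>a)\le a\}.
$$
Since no moments are assumed, we center and measure time by truncated moments. Fix $a\ge\fm$ and put
$$
\bar\xi_j=\xi_j\bbI(|\xi_j|\le a),\qquad \zeta_j=\bar\xi_j-\bbE\bar\xi_j,\qquad t_k=\sum_{j\le k}\bbE\zeta_j^2,\qquad W(t)=\sum_{j:\,t_j\le t}(\xi_j-\bbE\bar\xi_j).
$$
We assume that the row is scaled so that $t_n\le2$. This is the case if the medians vanish and the variances sum to one. The processes $W$ and $B$ are considered on $[0,t_n]$.

By Strassen's theorem, $d_P(W,B)$ is the infimum of the $\ve>0$ for which some coupling satisfies $\bbP(\|W-B\|>\ve)\le\ve$. The L\'evy distance $d_L(U,V)$ is the infimum of the $\ve>0$ such that $\bbP(U>x+\ve)\le\bbP(V>x)+\ve$ for all $x$, and the same holds with $U$ and $V$ exchanged. Set
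$$
\dl(W,B)=\sup d_L\Big(\sum_ic_iW(s_i),\sum_ic_iB(s_i)\Big),
$$
where the supremum is over all finite sums with $\sum|c_i|\le1$. Clearly $\dl\le d_P$.

A \emph{step function} $\la$ is a finite linear combination of indicators of intervals $(u,v]\subset(0,t_n]$. We denote by $T(\la)$ its total variation on $\bbR$, and write $\langle\la,f\rangle=\int\la\,df$. This is a sum $\sum c_if(s_i)$ with $\sum|c_i|=T(\la)$. For every interval $I=(u,v]$,
\begin{equation}\label{TV}
|\langle\la,f\rangle|\le T(\la)\|f\|,\qquad 2\|\la\|_\infty\le T(\la),\qquad T(\la\bbI_I)\le T(\la).
\end{equation}
Define
\begin{equation}\label{Rdef}
R(\la)=\sum_{j}\ln\bbE e^{\la(t_j)\zeta_j}-\frac12\|\la\|_2^2,\qquad\|\la\|_2^2=\int\la(t)^2dt.
\end{equation}
Note that $R$ is additive over step functions with disjoint supports. Let $\fr$ be the infimum of the $\ve\in(0,1]$ such that
\begin{equation}\label{Lap}
|R(\la)|\le\ve T(\la)+\sqrt\ve\quad\text{whenever}\quad\|\la\|_2^2\le\ln(1/\ve)\ \text{ and }\ \ve T(\la)\le\ln(1/\ve).
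\end{equation}
Condition \eqref{Lap} becomes weaker as $\ve$ increases.

\subsection{A functional CLT with the exact rate}

\begin{theorem}\label{MainThm}
For every row of independent random variables and every $a\ge\fm$ as above,
\begin{equation}\label{Two}
\fr\le C\big(a+\dl(W,B)\big)\qquad\text{and}\qquad d_P(W,B)\le C(a+\fr).
\end{equation}
If the $\xi_j$ are centered at their medians and $a=\fm$, then
$$
d_P(W,B)\asymp\fm+\dl(W,B)\asymp\fm+\fr.
$$
\end{theorem}

The main part of Theorem \ref{MainThm} is the following strong approximation, in which the permitted error is taken as the unit of length.

\begin{theorem}\label{Core}
There are absolute constants $c_0,C_0,L_0>0$ with the following property. Let $L\ge L_0$, and let $X_1,\dots,X_n$ be independent and centered, with $|X_j|\le1$ and $V_j:=\bbE X_j^2\le1/L$. Put $t_k=V_1+\dots+V_k$ and $S(t)=\sum_{t_j\le t}X_j$, and define $R$ by \eqref{Rdef} with $X_j$ in place of $\zeta_j$. Suppose that $t_n\le e^{c_0L}$ and that
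\begin{equation}\label{H}
|R(\la)|\le1+T(\la)\quad\text{whenever}\quad\|\la\|_2^2\le L\ \text{ and }\ \|\la\|_\infty\le L.
\end{equation}
Then $S$ and $B$ can be coupled so that $\bbP(\|S-B\|>C_0)\le e^{-c_0L}$.
\end{theorem}

\subsection{Additional results}
We now turn to the usual normalization. Suppose that $\bbE\xi_j=0$, $\bbE\xi_j^2>0$ and $\sum_j\bbE\xi_j^2=1$. Put $s_k=\sum_{j\le k}\bbE\xi_j^2$ and $W_n(t)=\sum_{s_j\le t}\xi_j$ for $t\in[0,1]$. This process is within $\max_j|\xi_j|$ of the one in \cite{Haf}. Since $B$ is continuous, we always have $\fm+\dl(W_n,B)\le3d_P(W_n,B)$.

\begin{corollary}\label{Standard}
Suppose that $\fm+\dl(W_n,B)\le\ve\le1/2$ and that
\begin{equation}\label{Lind}
\sum_j\bbE[\xi_j^2;|\xi_j|>\ve]\le\ve^2/\ln(1/\ve).
\end{equation}
Then $d_P(W_n,B)\le C\ve$.
\end{corollary}

For iid rows no condition like \eqref{Lind} is needed.

\begin{corollary}\label{IID}
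If $\xi_1,\dots,\xi_n$ are iid with mean zero and variance $1/n$, where $n\ge2$, then
$$
d_P(W_n,B)\asymp\fm+\sqrt{\frac{\ln n}n}+\max_{k\le n}d_L\big(\xi_1+\dots+\xi_k,\,B(k/n)\big).
$$
\end{corollary}

\subsection{Additional remarks}

\begin{remark}
When $V_j\asymp1/L$ and $\ln t_n\asymp L$, the error in Theorem \ref{Core} has the order of the largest oscillation of $B$ between two jumps of $S$, so it cannot be improved. In this situation Theorem \ref{Sakh} gives at best an error of order $\sqrt L$. Unlike in \cite{GZ}, the summands may be discrete.
\end{remark}

\begin{remark}
The constants produced by the proof are very large, and we have not tried to optimize them. For the usual normalization and non-identically distributed summands, we do not claim that \eqref{Lind} can be omitted.
\end{remark}

\section{Application to weighted sums, and an $\alpha$-mixing example}

\subsection{Weighted sums of random signs}
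Let $\xi_j=\pm a_j$ with independent symmetric signs, where $a_j>0$ and $\sum a_j^2=1$. Put $a=\max a_j$, $l=\ln(e/a)$ and $\varphi(x)=\min(x^2,x^4)$. For a set $I$ of consecutive indices write $\sigma_I^2=\sum_{j\in I}a_j^2$.

\begin{corollary}\label{Signs}
We have $d_P(W_n,B)\asymp M$, where
$$
M=\max_IM_I,\qquad M_I=\frac{\sigma_I}{\sqrt l}\sum_{j\in I}\varphi\Big(\frac{a_j\sqrt l}{\sigma_I}\Big).
$$
\end{corollary}

\begin{proof}
Here $W=W_n$ and $d_P(W_n,B)\ge a/2$, so $d_P(W_n,B)\asymp a+\fr$ by \eqref{Two}. Note that $a\sqrt l\le M\le al$ and $x^2/2-\ln\cosh x\asymp\varphi(x)$.

Let $\|\la\|_2^2\le l$ and $MT(\la)\le l$. Then $\sum a_j^2\la(t_j)^2$ differs from $\|\la\|_2^2$ by at most $a^2T(\la)^2\le MT(\la)\le l$. Hence every maximal run $I$ of indices with $|\la(t_j)|>u$ satisfies $u^2\sigma_I^2\le2l$, and so $\sum_{j\in I}\varphi(a_ju)/u\le4M$. The integral over $u>0$ of the number of runs is at most $T(\la)$. Since $\varphi(x)\le4\int_0^{|x|}\varphi(y)\,dy/y$, we get $|R(\la)|\le CMT(\la)$. Thus $a+\fr\le CM$.

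Conversely, let $\ve>a+\fr$. To prove $M\le C\ve$ we may assume that $a$ is small and $\ve\le\sqrt a$, so that $\ln(1/\ve)\ge l/3$. Since $M_I\le\min(\sigma_I\sqrt l,\,a^2l^{3/2}/\sigma_I)$, we may also assume that $\ve/\sqrt l\le\sigma_I\le\sqrt\ve$. Apply \eqref{Lap} to the function equal to $\sqrt l/(6\sigma_I)$ on the time interval of $I$. This gives $M_I\le C(\ve+\sigma_I\sqrt\ve)\le C\ve$.
\end{proof}

\begin{example}
Suppose that at least $l$ of the weights are equal to $a$ and that the others are extremely small. If successive large weights are separated by small ones of total variance $(m-1)a^2$, the rate is $a(\sqrt l+l/m)$. If the same weights are arranged in decreasing order, the rate is $al$.
\end{example}

\subsection{The role of independence}

\begin{example}\label{MixEx}
Let $b$ be a large integer, $n=b\lceil e^b\rceil$ and $p=n^{-1.4}$. Split iid standard normal variables $G_1,\dots,G_n$ into blocks of length $b$. Call a block bad if its sum exceeds $z\sqrt b$ in absolute value, where $z\sim\sqrt{2.8\ln n}$ is chosen so that this has probability $p$. Put $\xi_j=G_j/\sqrt n$ in good blocks and $\xi_j=0$ in bad ones, and let $W_n(t)=\sum_{j\le nt}\xi_j$. The $\xi_j$ are symmetric, and the variance of $W_n(k/n)$ is $(1+O(p\ln n))k/n$. The blocks are independent, and each is within $p$ of a product law in total variation. Hence the mixing coefficients satisfy $\alpha_n(k)\le3e^{-k}$. We claim that
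$$
\fm+\dl(W_n,B)\le Cn^{-1/2}\sqrt{\ln n},\qquad\text{while}\qquad d_P(W_n,B)\ge cn^{-1/2}\ln n.
$$

With probability at least $n^{-0.46}$ some block increment of $B$ exceeds $\sqrt{2.9\,b\ln n/n}$, while no block increment of $W_n$ exceeds $z\sqrt{b/n}$. This proves the second inequality. In the first one the bound on $\fm$ is clear, and we may replace $B$ by the Gaussian walk. A linear functional of that walk is a sum of independent Gaussian block contributions $U_i$, with variances $v_1\ge v_2\ge\cdots$. The same functional of $W_n$ is $\sum U_i\bbI(\text{block }i\text{ is good})$. Removing the first $k=\lceil n^{0.9}\rceil$ indicators costs $kp\le2n^{-1/2}$ in total variation. It creates an independent Gaussian term of variance $v\ge kv_k$. By Taylor's formula and symmetry, removing the $i$-th indicator, $i>k$, then changes the distribution function by at most $\bbE[U_i^2;\text{block }i\text{ is bad}]/v\le Cp\ln n/k$. These errors sum to $o(n^{-1/2})$.
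\end{example}

\section{First step of the proofs: from L\'evy distances to Laplace transforms}\label{Red}
In this section we deduce Theorem \ref{MainThm} from Theorem \ref{Core}. We write $l=\ln(1/\ve)$. Since all our distances are at most one, we may always assume that $\ve$ is smaller than any given absolute constant.

\begin{lemma}\label{LevyLap}
There is $c>0$ such that the following holds for small $\ve$ and $b,v\le cl$. Let $Z=Z_1+\dots+Z_n$ have independent terms with $|Z_j|\le b$. Suppose that for every sum $U$ of consecutive terms there is a centered Gaussian variable $G$ of variance at most $v$ such that, for all $x$,
$$
\bbP(U>x+b)\le\bbP(G>x)+\ve\quad\text{and}\quad\bbP(G>x+b)\le\bbP(U>x)+\ve.
$$
Suppose also that for $U=Z$ the variance equals $v$. Then $|\ln\bbE e^Z-v/2|\le b+4\sqrt\ve$.
\end{lemma}

\begin{proof}
Put $y=b+\sqrt{2vl}$. Each $U$ satisfies $\bbP(|U|>y)\le4\ve$. By Etemadi's inequality, the partial sums started at any index leave $[-3y,3y]$ with probability at most $12\ve$. Restarting at the successive exit times, as in Hoffmann-J{\o}rgensen's inequality, gives $\bbP(Z>k(3y+b))\le(12\ve)^k$. If $c$ is small then $3y+b\le l/10$, and so $\bbP(Z>x)\le e^{-4x}$ for $x\ge l/2$. The Gaussian variable $G$ associated with $Z$ obeys the same bound. Splitting $\bbE e^Z=\int e^x\bbP(Z>x)\,dx$ at $l/2$, we get $\bbE e^Z\le e^b\bbE e^G+2\sqrt\ve$. Likewise $\bbE e^G\le e^b\bbE e^Z+2\sqrt\ve$. The lemma follows because $\bbE e^G=e^{v/2}\ge1$.
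\end{proof}

The next lemma uses independence to enlarge the range of $\la$.

\begin{lemma}\label{Split}
Let $0\le\alpha\le u$ and let $K$ be a positive integer. Suppose that $|R(\la)|\le\ve T(\la)+\alpha$ whenever $\|\la\|_2^2\le u$ and $\ve T(\la)\le u$. Then
$$
|R(\la)|\le(K+4)(\ve T(\la)+\alpha)\quad\text{whenever}\quad\|\la\|_2^2\le Ku\ \text{ and }\ \ve\|\la\|_\infty\le u/4.
$$
In particular, if $|R(\la)|\le C(\ve T(\la)+\sqrt\ve)$ whenever $\|\la\|_2^2\le cl$ and $\ve T(\la)\le cl$, then $\fr\le C'\ve$.
\end{lemma}

\begin{proof}
Write $T=T(\la)$. Cut the time interval at $K$ points or fewer so that $\int\la^2\le u$ on each piece. Make at most $2\ve T/u$ further cuts so that the variation of $\la$ in the interior of each piece is at most $u/(2\ve)$. The assumption then applies to the restriction of $\la$ to each piece. Every cut increases the sum of the total variations by at most $2\|\la\|_\infty\le\min(T,u/(2\ve))$. Hence $|R(\la)|\le(K+2)\ve T+\alpha(K+1+2\ve T/u)$, which gives the first statement. The second follows from the first, applied with $C\ve$ in place of $\ve$, $u=cl$ and $K=\lceil1/c\rceil$.
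\end{proof}

\begin{proof}[Proof of Theorem \ref{MainThm} based on Theorem \ref{Core}]
Let $\ve>a+\dl(W,B)$ and $Z_j=\la(t_j)\zeta_j$. Outside an event of probability at most $a$, a sum of consecutive $Z_j$ equals $\langle\la\bbI_I,W\rangle$ for an interval $I$. By \eqref{TV}, Lemma \ref{LevyLap} applies with $b=\ve T(\la)$ and $v=\|\la\|_2^2$, provided that both are at most $cl$. Lemma \ref{Split} now gives the first inequality in \eqref{Two}.

Next, let $\ve>a+\fr$. We claim that $\bbE\zeta_j^2\le100\ve^2/l$. Otherwise there is an interval $I$ of length $100\ve^2/l$ which contains no $t_i$. For $\la=l(10\ve)^{-1}\bbI_I$ we would have $|R(\la)|=l/2$ and $\ve T(\la)=l/5$, contrary to \eqref{Lap}. Put
$$
K=\lceil2/c_0\rceil,\qquad L=Kl,\qquad x=100K\ve,\qquad X_j=\zeta_j/x.
$$
Then $|X_j|\le1$, $\bbE X_j^2\le1/L$ and $\sum\bbE X_j^2\le\ve^{-2}\le e^{c_0L}$. The change of scale $\la(t)\mapsto x\la(x^2t)$ preserves $R$ and $\|\la\|_2$, and multiplies $T(\la)$ and $\|\la\|_\infty$ by $x$. So Lemma \ref{Split} with $u=l$ yields \eqref{H}. Theorem \ref{Core} gives a coupling with $\bbP(\|W-B\|>C_0x)\le a+\ve^2$. This proves the second inequality in \eqref{Two}.

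It remains to show that $\fm\le8d_P(W,B)$ when the medians vanish. Let $\ve>d_P(W,B)$. With probability at least $1-\ve$ all the jumps of $W$, including $W(0)$, are at most $2\ve$ in absolute value. Each jump is a sum over a group of indices with equal $t_j$. If $(\xi_j')$ is an independent copy of $(\xi_j)$, then the symmetrization inequality and L\'evy's inequality for the largest term (see \cite[Proposition 2.3]{LT}) give
$$
\bbP(\max_j|\xi_j|>4\ve)\le2\bbP(\max_j|\xi_j-\xi_j'|>4\ve)\le8\ve.\qedhere
$$
\end{proof}

\section{Gaussian approximation on a window via induction on scales}\label{Win}
In this section and the next one we work under the assumptions of Theorem \ref{Core}, and $L$ is large in terms of all the absolute constants that appear. Section \ref{S51} introduces the blocks, Section \ref{S52} states the main estimate and reduces it to three lemmas, and Sections \ref{S53}--\ref{S55} prove these lemmas.

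We write $A^D$ for the open $D$-neighborhood of a set of paths, and $F^D(f)=\sup\{F(g):\|g-f\|<D\}$. Integration over level sets shows that if $P_1(A)\le e^\theta P_2(A^D)+\delta$ for all the sets $A=\{F>x\}$, $x>0$, where $F\ge0$, then
\begin{equation}\label{Layer}
\int F\,dP_1\le e^\theta\int F^D\,dP_2+\delta\sup F.
\end{equation}
The letter $\eta$ denotes any quantity bounded by $\exp(-2L+CL^{3/4})$. The symbol $\sum_I$ stands for the sum over the $j$ with $t_j\in I$. Note that $|\sum_IV_j-|I||\le1/L$ for every interval $I$.

\subsection{Windows, blocks and the excess}\label{S51}
We discard the summands with $V_j=0$. We then append independent symmetric signs of a very small size, so that the time interval splits into at most $e^{c_0L}$ \emph{windows}. These are intervals with endpoints among $0,t_1,t_2,\dots$ and lengths in $[L,L+1]$. As the size of the signs tends to zero, their contribution to $R(\la)$ is $o(1)(1+T(\la))$, uniformly for $\|\la\|_\infty\le L$. So \eqref{H} remains true with an extra factor $2$. Set
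$$
\Pi(\la)=T(\la)+\frac1L\int|\la|^3dt,\qquad\text{so that}\qquad\Pi(\la+\mu)\le4\Pi(\la)+4\Pi(\mu).
$$

\begin{lemma}\label{Ext}
(i) If $\la$ is supported in a window and $\|\la\|_\infty\le L$, then $|R(\la)|\le C(1+\Pi(\la))$.

(ii) For $1\le\rho\le\sqrt L$ put $\psi_j=\bbE[\cosh(\rho X_j)-1-\rho^2X_j^2/2]$ and $\chi_j=\ln(1+\psi_j)+V_j^2\rho^4$. Then $\sum_I\chi_j\le C(\rho+|I|\rho^4/L)$ for every interval $I$ in a window.
\end{lemma}

\begin{proof}
(i) Cut the window into intervals $I$ with $\int_I\la^2=L$ and a last interval with $\int\la^2\le L$. For each of the former, $L^{-1}\int_I|\la|^3$ is at least $\min_I|\la|$, and by H\"older's inequality it is at least $1/2$. Moreover, $T(\la\bbI_I)$ is at most $2\min_I|\la|$ plus twice the variation of $\la$ in the interior of $I$. Now apply \eqref{H} to each piece and add.

(ii) Let $X_j'$ be an independent copy of $X_j$. By Jensen's inequality, applied to the terms of order at least four,
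$$
\bbE e^{\rho X_j}\,\bbE e^{-\rho X_j}=\bbE\cosh\rho(X_j-X_j')\ge1+V_j\rho^2+\psi_j.
$$
Since $V_j\rho^2\le1$, the logarithm of the right side is at least $V_j\rho^2-\frac12V_j^2\rho^4+\frac12\ln(1+\psi_j)$. Sum over $I$, apply (i) to $\pm\rho\bbI_I$, and use $\sum_IV_j^2\rho^4\le1+|I|\rho^4/L$.
\end{proof}

Fix a window, of length $N$, and put $q=\lceil L^{1/1000}\rceil$. For $0\le k\le1001$ divide the window into equal \emph{blocks of level $k$}, of length $\ell_k=Nq^{k-1001}$. Thus $\ell_k\asymp q^{k-1}$. Divide the blocks of level $0$ into equal \emph{cells} with length in $[400/L,800/L]$.

For a block $J=(a,b]$ let $\cX_J$ be the space of continuous functions on $[a,b]$ which vanish at $a$ and are linear on cells. Its dual consists of the step functions on $J$ which are constant on cells, and we call them \emph{tilts}. For a probability measure $P$ on $\cX_J$ and a tilt $\mu$, let $P^\mu$ be the probability measure proportional to $e^{\langle\mu,f\rangle}P(df)$.

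Let $Q_J$ be the law of $B(t)-B(a)$, interpolated linearly on cells. For $s\in\bbR$ let $\bbP_s$ be the measure under which the $X_j$ are independent, with laws reweighted by $e^{sx}$. Let $P_{J,s}$ be the law under $\bbP_s$ of $S(t)-S(a)-s(t-a)$, interpolated in the same way. Then
\begin{equation}\label{LogLap}
\ln\int e^{\langle\mu,f\rangle}dP_{J,s}=\frac12\|\mu\|_2^2+R(s\bbI_J+\mu)-R(s\bbI_J).
\end{equation}
If $J$ has level $k$, we call $(J,s)$ \emph{admissible} when $|s|\sqrt{\ell_k}\le(10^5-10k)\sqrt L$, and we define the \emph{excess}
\begin{gather*}
E(J,s)=\max\big\{|R(s\bbI_J+\mu)-R(s\bbI_J)|-\Gamma_k\Pi(\mu):\ \mu\text{ a tilt},\ \|s\bbI_J+\mu\|_\infty\le L\big\},\\
\hat E(J,s)=E(J,s)+L^{0.1}|J|\,\bbI(|s|>2^{-k}L^{0.4}).
\end{gather*}
Here $\Gamma_k=4^{1001-k}\Gamma$, and $\Gamma$ is an absolute constant which is fixed by the next lemma.

\begin{lemma}\label{Exc}
If $\Gamma$ is large enough, then the following holds for every admissible $(J,s)$.

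(i) We have $0\le E(J,s)\le\hat E(J,s)\le L^{0.6}$. For every tilt $\mu$ with $\|\mu\|_2^2\le100L$,
\begin{equation}\label{ExcB}
|R(s\bbI_J+\mu)-R(s\bbI_J)|\le E(J,s)+CT(\mu).
\end{equation}

(ii) Let $J$ have level $k\ge1$, and let $J_1,\dots,J_q$ be its blocks of level $k-1$. If $\mu=\sum\mu_i\bbI_{J_i}$ and $\|\mu\|_2^2\le100L$, then the pairs $(J_i,s+\mu_i)$ are admissible and
$$
\sum_i\hat E(J_i,s+\mu_i)\le C\big(\hat E(J,s)+T(\mu)\big).
$$

(iii) If $J$ is a window, then $|\sum_J\bbE X_j^3|+\sum_J\bbE X_j^4\le C$, and $\hat E(J,s)=0$ for $|s|\le1$.
\end{lemma}

\begin{proof}
(i) By Lemma \ref{Ext}(i), $E(J,s)\le C(1+\Pi(s\bbI_J))\le C(1+|s|)\le C\sqrt{qL}$. If $|s|>2^{-k}L^{0.4}$ then $|J|\le CL^{0.2}$, which bounds the second term of $\hat E$. For \eqref{ExcB}, note that $\|\mu\|_\infty\le L/2$ and $\Pi(\mu)\le CT(\mu)$.

(ii) Admissibility is immediate. Let $\nu_i$ attain the maximum defining $E_i=E(J_i,s+\mu_i)$. Let $\mathcal I$ be the set of $i$ for which the difference inside the absolute value has a given sign, and put $\nu=\sum_{i\in\mathcal I}\nu_i$. By the additivity of $R$,
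\begin{align*}
\sum_{i\in\mathcal I}\big(E_i+4\Gamma_k\Pi(\nu_i)\big)&=|R(s\bbI_J+\mu+\nu)-R(s\bbI_J+\mu)|\\
&\le2E(J,s)+5\Gamma_k\Pi(\mu)+4\Gamma_k\sum_{i\in\mathcal I}\Pi(\nu_i).
\end{align*}
Hence $\sum_iE_i\le4E(J,s)+CT(\mu)$. If $|s|>2^{-k}L^{0.4}$, the second terms of the $\hat E(J_i,s+\mu_i)$ sum to at most that of $\hat E(J,s)$. Otherwise only blocks with $|\mu_i|>2^{-k}L^{0.4}$ contribute, and their total length is at most $CL^{0.2}$. If there are any, their contribution is at most $CL^{0.3}\le T(\mu)$.

(iii) Lemma \ref{Ext}(ii) with $\rho=1$ bounds the fourth moments. Let $|s|\le1$, let $\nu$ be a tilt with $T(\nu)=1$, and put $r(x)=R(s\bbI_J+x\nu)$. On $[-1,1]$ we have $|r|\le C$ and $|r^{(4)}|\le C\sum_J\bbE X_j^4\le C$. Therefore $|r'|+|r'''|\le C$ there. The choice $s=0$, $\nu=\bbI_J/2$ bounds the third moments. The bound on $r'$ gives $|R(s\bbI_J+\mu)-R(s\bbI_J)|\le C\Pi(\mu)$ when $T(\mu)\le1$. When $T(\mu)>1$ this follows from Lemma \ref{Ext}(i). These constants do not depend on $\Gamma$.
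\end{proof}

\subsection{The main estimate}\label{S52}
In the rest of this section $(J,s)$ is admissible of level $k$. We write $P=P_{J,s}$, $Q=Q_J$, $E=E(J,s)$ and $\hat E=\hat E(J,s)$. The pair $(P_1,P_2)$ is either $(P,Q)$ or $(Q,P)$, and $\Lambda_i(\mu)=\ln\int e^{\langle\mu,f\rangle}dP_i$. By \eqref{LogLap} and \eqref{ExcB} there is an absolute constant $b$ such that
\begin{equation}\label{Both}
\big|\Lambda_i(\mu)-\tfrac12\|\mu\|_2^2\big|\le E+bT(\mu)\qquad\text{for }\|\mu\|_2^2\le100L,\quad i=1,2.
\end{equation}

\begin{proposition}\label{Prop}
For each level $k$ there is an absolute constant $D_k$ such that for all Borel sets $A\subset\cX_J$,
$$
P_1(A)\le\exp(D_k\hat E+L^{-2})\,P_2(A^{D_k})+\eta.
$$
\end{proposition}

Put $\tau_k=q^2/\sqrt{\ell_k}$, so that $\tau_0\ge1$ and $\tau_k\le Cq^{5/2}$. On each level we first prove the weaker estimate
\begin{equation}\label{Crude}
P_1(A)\le e^{C(\hat E+\tau_k)}P_2(A^C)+\eta.
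\end{equation}

\begin{lemma}\label{Base}
Inequality \eqref{Crude} holds on level $0$.
\end{lemma}

\begin{lemma}\label{Step}
If Proposition \ref{Prop} holds on level $k-1$, then \eqref{Crude} holds on level $k$.
\end{lemma}

\begin{lemma}\label{Low}
If $|s|\le L^{0.4}$ and $E\le\tau_k$, then $P$ and $Q$ can be coupled so that the two paths are within distance $C$ outside an event of probability $e^{-2q^5}$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{Prop} based on Lemmas \ref{Base}--\ref{Low}]
The number of levels is an absolute constant, so it is enough to deduce the proposition on level $k$ from \eqref{Crude} on level $k$. This is trivial if $\hat E\ge\tau_k$. Suppose that $\hat E<\tau_k$. Since $L^{0.1}|J|>\tau_k$, we have $|s|\le L^{0.4}$, and Lemma \ref{Low} applies. So for some absolute $D$ and all $A$,
$$
P_1(A)\le P_2(A^D)+e^{-2q^5}\qquad\text{and}\qquad P_1(A)\le e^{D\tau_k}P_2(A^D)+\eta.
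$$
Let $G=A^D$ if $P_2=Q$, and $G=A$ if $P_1=Q$. If $Q(G)\ge e^{-q^5}$, the first inequality gives $P_1(A)\le\exp(L^{-2})P_2(A^D)$. Otherwise Lemma \ref{Iso}(ii) gives
$$
Q(G^1)\ge e^{\sqrt q\,\tau_k/2}Q(G)\ge e^{D\tau_k}Q(G).
$$
We now use the second inequality, for $A$ if $P_2=Q$ and for $A^1$ if $P_1=Q$. In both cases $P_1(A)\le P_2(A^{D+1})+\eta$.
\end{proof}

\subsection{Proof of Lemma \ref{Base}}\label{S53}
On a short block both measures are governed by the functional
$$
\cE(f)=\max_{\|\mu\|_2^2\le30L}\Psi_f(\mu),\qquad\Psi_f(\mu)=\langle\mu,f\rangle-\tfrac12\|\mu\|_2^2-(b+1)T(\mu).
$$
This is a dual form of the energy of a taut string, cf.\ \cite{LS}. We shall prove that
\begin{gather}
P_1(\cE\ge x)\le e^{E+2-x}\qquad\text{for all }x,\label{Up}\\
P_2(\{f\}^C)\ge e^{-\cE(f)-C(1+E)}\qquad\text{if }\cE(f)\le3L.\label{Down}
\end{gather}
The lemma follows by taking $x=\inf_A\cE$. If $x\ge2L$ then $P_1(A)\le\eta$. Otherwise we apply \eqref{Down} to some $f\in A$ with $\cE(f)\le x+1$.

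To prove \eqref{Up}, put $h=\ln(4L)$ and round a tilt $\mu$ to $\mu'=h\lfloor\mu/h+U\rfloor$, where $U$ is a single uniform variable on $[0,1)$. Then $\bbE\mu'=\mu$ and $\bbE\|\mu'\|_2^2\le\|\mu\|_2^2+h^2|J|\le\|\mu\|_2^2+1$. Since the rounding is monotone and fixes zero, $\bbE T(\mu')=T(\mu)$. So if $\cE(f)\ge x$, then $\Psi_f(\mu')\ge x-1$ for some $h\mathbb Z$-valued tilt $\mu'$ with $\|\mu'\|_2^2\le100L$. For a given $\mu'$, Markov's inequality and \eqref{Both} bound the probability of this event by $e^{E+1-x-T(\mu')}$. There are at most $(2L)^i$ such tilts with $T(\mu')=ih$. Thus $\sum_{\mu'}e^{-T(\mu')}\le2$, and \eqref{Up} follows.

To prove \eqref{Down}, let $b'$ be a large constant and $b''=2b+1+b'$. Let $\mu$ maximize
$$
\tilde\Psi(\mu)=\langle\mu,f\rangle-\Lambda_2(\mu)-b''T(\mu)
$$
over $\|\mu\|_2^2\le30L$. Then $0\le\tilde\Psi(\mu)\le\Psi_f(\mu)+E-b'T(\mu)$. Since
$$
\Psi_f(\mu)=2\Psi_f(\mu/2)-\tfrac14\|\mu\|_2^2\le6L-\tfrac14\|\mu\|_2^2,
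$$
we get $\|\mu\|_2^2\le25L$, so the maximum is attained in the interior. Let $\bar f=\nabla\Lambda_2(\mu)$ be the mean of $P_2^\mu$. The first order condition says that $\langle\nu,f-\bar f\rangle\le b''T(\nu)$ for all tilts $\nu$, with equality at $\nu=\mu$. Hence $\|f-\bar f\|\le2b''$ and $\langle\mu,\bar f\rangle-\Lambda_2(\mu)=\tilde\Psi(\mu)$. Changing the measure, we obtain
$$
P_2(\{\bar f\}^{20})\ge e^{-\tilde\Psi(\mu)-20T(\mu)}P_2^\mu(\{\bar f\}^{20})\ge e^{-\cE(f)-E+(b'-20)T(\mu)}P_2^\mu(\{\bar f\}^{20}).
$$
If $P_2=Q$, the last probability is at least $1/2$. If $P_2=P$, Lemma \ref{Ball} shows that it is at least $e^{-v}$, where $v$ is the total variance of the tilted summands. A further tilt of size at most one changes their densities, and hence their variances, by a factor of at most $e^2$. So by \eqref{Both},
$$
v\le e^2\big(\Lambda_2(\mu+\bbI_J)+\Lambda_2(\mu-\bbI_J)-2\Lambda_2(\mu)\big)\le C(1+E+T(\mu)),
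$$
where $C$ does not depend on $b'$. Taking $b'=C+20$ proves \eqref{Down}.\qed

\subsection{Proof of Lemma \ref{Step}}\label{S54}
We may assume that $A$ is open. Write $\ell=\ell_{k-1}$ and $D=D_{k-1}$, and note that $q(\ell^{-1/2}+\ell^{-1})\le C\tau_k$. A path $f\in\cX_J$ is a concatenation of $q$ pieces from $\cX_{J_1},\dots,\cX_{J_q}$. Let $y_i(f)$ be its increment over $J_i$ divided by $\ell$. We identify vectors in $\bbR^q$, such as $y(f)$, with step functions which are constant on each $J_i$. Put
$$
\cM=\{\mu\in\bbR^q:\|\mu\|_2^2\le100L\},\qquad\omega=\ell^{-1/2},\qquad\omega'=\omega+4D/\ell.
$$
Let $\cC_\mu=\{f:\|y(f)-\mu\|_\infty<\omega\}$, and define $\cC'_\mu$ in the same way with $\omega'$. Then $(\cC_\mu)^{2D}\subset\cC_\mu'$. On $\cM$ we have $T(\mu)\le Cq\sqrt L\le L^{3/4}$.

\subsubsection*{Step 1: comparison of the tilted measures}
We claim that for $\mu\in\cM$ and open $G\subset\cC_\mu$,
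\begin{equation}\label{Tilted}
P_1^\mu(G)\le e^{C(\hat E+\tau_k+T(\mu))}P_2^\mu(G^{2D})+\eta.
\end{equation}
Under both $P^\mu$ and $Q^\mu$ the pieces are independent. After the drift $\mu_i$ is subtracted, the $i$-th piece has law $P_{J_i,s+\mu_i}$ and $Q_{J_i}$, respectively. So the induction hypothesis compares the two laws of this piece, with the exponent $\theta_i=D\hat E(J_i,s+\mu_i)+L^{-2}$.

Let $\pi_i$ be the law of a path whose first $i$ pieces come from $P^\mu$ and whose other pieces come from $Q^\mu$. For open $G\subset\cC'_\mu$ let $G^{(i)}$ be the set of paths $f+\phi$, where $f\in G$, $\|\phi\|<D$, and $\phi$ vanishes outside $J_i\cup J_{i+1}$ (with $J_{q+1}=\emptyset$). Fix the first $i-1$ pieces. Let $F(x)$ and $\tilde F(x)$ be the probabilities of $G$ and $G^{(i)}$ when the $i$-th piece is $x$ and the later pieces come from $Q^\mu$.

Suppose that $\|x-x'\|<D$, and let $z$ be the increment of $x-x'$ over $J_i$. Replacing $x$ by $x'$ and adding the drift $z/\ell$ to the next piece, if there is one, maps $G$ into $G^{(i)}$. On $G$ this changes the Gaussian density of the next piece by a factor of at most $\exp(|z||y_{i+1}-\mu_{i+1}|+z^2/\ell)$. Therefore $F^D\le\exp(D\omega'+D^2/\ell)\tilde F$. By \eqref{Layer}, for either ordering $(\pi,\pi')$ of $\pi_{i-1}$ and $\pi_i$,
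$$
\pi(G)\le\exp(\theta_i+D\omega'+D^2/\ell)\,\pi'(G^{(i)})+\eta.
$$
We apply this for $i=1,\dots,q$, or in the reverse order. Each time point is affected by at most two perturbations, so all the sets which arise from an initial $G\subset\cC_\mu$ lie in $G^{2D}\subset\cC'_\mu$. Lemma \ref{Exc}(ii) now gives \eqref{Tilted}.

\subsubsection*{Step 2: removing the tilt}
On $\cC_\mu$ we have $\frac12\|\mu\|_2^2-\langle\mu,f\rangle\le\frac12\|\mu-y(f)\|_2^2\le q$. So by \eqref{Both} the function $\bbI_{A\cap\cC_\mu}(f)e^{\Lambda_1(\mu)-\langle\mu,f\rangle}$ is at most $\exp(CL^{3/4})$. Apply \eqref{Tilted} and \eqref{Layer} to it, and use \eqref{TV} and \eqref{Both}. We obtain, with an absolute constant $C_1$,
\begin{equation}\label{Local}
P_1(A\cap\cC_\mu)\le e^{C(\hat E+\tau_k)+C_1T(\mu)}P_2(A^{2D}\cap\cC'_\mu)+\eta.
\end{equation}
Put $g(f)=C_1T(y(f))$. On $\cC'_\mu$ we have $|C_1T(\mu)-g|\le C\tau_k$.

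We move the factor $e^{C_1T(\mu)}$ to the side of $Q$ and integrate \eqref{Local} over $\cM$ against $(2\omega)^{-q}d\mu$. The total mass is at most $(10\sqrt L)^q$. For each $f$, the set of $\mu$ with $f\in\cC'_\mu$ has mass at most $(\omega'/\omega)^q\le e^{C\tau_k}$. If $\|y(f)\|_2\le9\sqrt L$, the set of $\mu\in\cM$ with $f\in\cC_\mu$ has mass one. If $\|y(f)\|_2>9\sqrt L$, then $\langle\mu,f\rangle\ge18L$ for some $\mu$ in a fixed net of at most $5^q$ points of the sphere $\|\mu\|_2=4\sqrt L$. By \eqref{Both} this has probability at most $\eta$. We conclude that
\begin{equation}\label{Weighted}
P(A)\le e^{C(\hat E+\tau_k)}\int_{A^{2D}}e^{g}\,dQ+\eta,\qquad\int_Ae^{-g}\,dQ\le e^{C(\hat E+\tau_k)}P(A^{2D})+\eta.
\end{equation}

\subsubsection*{Step 3: removing the weight}
Summation by parts gives $T(y(f))=\max_\phi\langle\phi',f\rangle$, where $\phi$ ranges over the continuous functions which are linear on each $J_i$ and satisfy $\|\phi\|\le1$. Under $Q$ the covariance of $f(t)$ and $\langle\phi',f\rangle$ is an increment of $\phi$, so it is at most $2$ in absolute value. By Lemma \ref{Lip}, the probability measures proportional to $e^{\pm g}Q$ can be coupled with $Q$ within distance $2C_1$. Moreover, $\int g\,dQ\le Cq/\sqrt\ell$ and $\|\phi'\|_2^2\le4q/\ell$. So Jensen's inequality and Gaussian concentration give $|\ln\int e^{\pm g}dQ|\le C\tau_k$. Together with \eqref{Weighted} this proves \eqref{Crude}.\qed

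\subsection{Proof of Lemma \ref{Low}}\label{S55}
Put $u=q^8$ and $\rho=|s|+u\le2L^{0.4}$. We split $J$ into $m$ equal blocks $K$, where $m=1$ if $k\le81$ and $m=u^3$ otherwise. In the second case $|K|\ge cq^{57}$. In both cases $|K|\rho^2/L\le C/u$; in the second one this follows from admissibility. Also $E\le\tau_k\le u/m$. With $\psi_j$ and $\chi_j$ as in Lemma \ref{Ext}, we thus have
\begin{equation}\label{Chi}
\sum\nolimits_K\chi_j\le C\rho^2/u,\qquad|R(\rho\bbI_I)|\le C\rho^2/u\quad\text{for intervals }I\subset K.
\end{equation}
We call a value of $X_j$ \emph{light} if $|X_j|\le1/\rho$, and \emph{heavy} otherwise. Then
$$
\psi_j\asymp\bbE[(\rho X_j)^4;\text{light}]+\bbE[e^{\rho|X_j|};\text{heavy}],\qquad V_j\rho^2\le4L^{-0.2}.
$$

\subsubsection*{Step 1: the light values carry the variance}
Put $b_j=\bbE[X_j^3;\text{light}]$, so that $|b_j|\le V_j/\rho$. We have $\bbE e^{\rho X_j}=1+V_j\rho^2/2+b_j\rho^3/6+O(\psi_j)$. Considering small and large $\psi_j$ separately, we get
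$$
\ln\bbE e^{\rho X_j}=V_j\rho^2/2+b_j\rho^3/6+O(\chi_j).
$$
By \eqref{Chi}, $|\sum_Ib_j|\le C/(\rho u)$ for $I\subset K$.

For $|z|\le\rho$ let $p_j(z)=\bbP_z(X_j\text{ is heavy})$. Since $\bbE e^{zX_j}\ge1$, we have $p_j(z)\le\min(1,C\psi_j)\le C\chi_j$. Let $m_j(z)$ and $v_j(z)$ be the mean and the variance of $X_j$ under $\bbP_z$, given that it is light. By Taylor's formula, the quantities $\bbE[X_j^ie^{zX_j};\text{light}]$ for $i=0,1,2$ are
$$
1+O(V_j\rho^2),\qquad O(V_j\rho),\qquad V_j+zb_j+O\big(\rho^{-2}\min(\psi_j,V_j\rho^2)\big).
$$
Hence $|m_j(z)|\le1/(2\rho)$, $v_j(z)\le C/L$ and $v_j(z)=V_j+zb_j+O(\chi_j/\rho^2)$. Summing, we find that for $I\subset K$ and $|z|\le\rho$,
\begin{equation}\label{Light}
\sum\nolimits_Iv_j(z)=|I|+O(1/u),\qquad\sum\nolimits_Ip_j(z)v_j(z)\le C/u.
\end{equation}

\subsubsection*{Step 2: the heavy values and the mean}
Let $X_j^z$ be equal to $X_j$ if $X_j$ is heavy, and to $m_j(z)$ otherwise. Let $w_j(z)$ be its variance under $\bbP_z$. Then
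$$
\frac{d^2}{dz^2}\ln\bbE e^{zX_j}=(1-p_j(z))v_j(z)+w_j(z).
$$
For an interval $I\subset J$ made of cells, put $r_I(x)=R((s+x)\bbI_I)-R(s\bbI_I)$. By \eqref{Light},
$$
r_K''(x)\ge\sum\nolimits_Kw_j(s+x)-C/u\quad\text{and}\quad r_I''(x)\ge-Cm/u\qquad\text{for }|x|\le u.
$$
By \eqref{ExcB}, $r_I(\pm u/m)\le Cu/m$. Taylor's formula then gives $|r_I'(0)|\le C$. Since $r_I'(0)=\sum_I\bbE_sX_j-s|I|$, this says that the mean path of $P$ is bounded by $C$. Similarly, $r_K(u)+r_K(-u)\le Cu$ gives
\begin{equation}\label{Heavy}
\int_{-u}^u(u-|x|)\sum\nolimits_Kw_j(s+x)\,dx\le Cu.
\end{equation}

Let $Y_j=X_j^s-\bbE_sX_j$, which is centered under $\bbP_s$, and let $\kappa_j(x)=\ln\bbE_se^{xY_j}$. We claim that $\kappa_j''(x)\le Cw_j(s+x)$ for $|x|\le u$. Indeed, both sides are variances of laws which consist of the heavy values and one more atom. Before normalization, the two laws agree on the heavy values, and the weights of the atom differ by a factor of at most $e^2$. The distances from the two positions of the atom to any heavy value differ by a factor of at most $3$. The claim follows by writing a variance as half the mean square distance between two independent copies.

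By \eqref{Heavy}, $\sum_K(\kappa_j(u)+\kappa_j(-u))\le Cu$, and all the terms are nonnegative. Doob's inequality gives a constant $C_2$ such that, for $x\ge0$,
\begin{equation}\label{Doob}
\bbP_s\Big(\max_t\Big|\sum_{t_j\in K,\ t_j\le t}Y_j\Big|>C_2+x\Big)\le2e^{-u(1+x)}.
\end{equation}

\subsubsection*{Step 3: the coupling}
We work under $\bbP_s$ and measure time from the left end of $J$. We call an event rare if its probability is at most $L^Ce^{-cq^6}$. Let $\cH$ be the $\sigma$-algebra generated by the $X_j^s$. Given $\cH$, the variables $X_j-X_j^s$ are independent, centered and bounded by $2/u$. Let $\vartheta(t)$ be the sum of their conditional variances up to time $t$. By Theorem \ref{Sakh} there is a Brownian motion $\beta$, independent of $\cH$, such that outside a rare event their partial sums are within distance $1$ of $\beta\circ\vartheta$.

The number of heavy values in $K$ has mean at most $C\rho^2/u$, and $\rho^2/u\ge u$. So outside a rare event from $\cH$ it is at most $C'\rho^2/u$ for every $K$. Then, by \eqref{Light} and the bound $v_j\le C/L$, the increment of $\vartheta$ over each interval $I\subset K$ is $|I|+O(1/u)$.

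For each $K$ use Brownian scaling to turn the piece of $\beta$ that corresponds to $K$ into a path of duration $|K|$, and concatenate these paths. On the rare event just excluded, keep $\beta$. The result is a Brownian motion $\tilde B$ independent of $\cH$. Outside a rare event, the time changes of size $O(1/u)$ cost at most $Cq^3/\sqrt u\le1$. The scaling factors are $1+O(1/(u|K|))$, and together they cost at most $Cmq^3/(u\sqrt{|K|})\le1$. Since the mean path is bounded, we conclude that outside a rare event the path with law $P$ is within $C$ of
$$
\tilde B(t)+\sum_{t_j\in J,\ t_j\le t}Y_j
$$
at the endpoints of all cells. If $m=1$, the lemma follows from \eqref{Doob}.

Let $m=u^3$. Let $Y_K$ be $\sum_KY_j$ if this sum is at most $C_2$ in absolute value, and $0$ otherwise. By \eqref{Doob} we have $|\bbE_sY_K|\le Ce^{-u}$, and we may replace the partial sums of the $Y_j$ by the piecewise linear path with the increments $Y_K$. If $\tilde B_K$ is the increment of $\tilde B$ over $K$, then $\tilde B_K+Y_K$ has density $e^g$ with respect to $N(0,|K|)$, where
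$$
g(y)=\ln\bbE_s\exp\big((yY_K-Y_K^2/2)/|K|\big).
$$
We have $|g(0)|\le1$, $|g'|\le C/|K|$ everywhere, and $|g'(y)|\le Cq^3|K|^{-3/2}$ for $|y|\le q^3\sqrt{|K|}$. Making $g$ constant on each side of this interval changes the law by at most $Ce^{-q^6/4}$ in total variation. So by Lemma \ref{Lip}, outside a rare event $\tilde B_K+Y_K$ is within $Cq^3/\sqrt{|K|}\le1/m$ of an $N(0,|K|)$ variable. We construct these variables independently for the different $K$, and independently of the bridges of $\tilde B$ over the blocks $K$. Attaching the bridges to the new increments gives the required Brownian motion.\qed

\section{Completing the proof of Theorem \ref{Core}: gluing the windows}\label{Glue}

\subsection{Replacing one window}
Let $\tilde S$ be obtained from $S$ by interpolating linearly on the cells and adding an independent Brownian bridge on each cell. Apply Lemma \ref{Ext}(i) to $\pm L$ times the indicator of a cell. By Doob's inequality, $|S-\tilde S|\le C$ on a given cell outside an event of probability $e^{-L}$. So it is enough to approximate $\tilde S$.

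Fix a window $J$ and shift it to $(0,N]$. Let $U$ be the process on $[0,\infty)$ which starts at zero, follows the increments of $\tilde S$ on the window, and continues as an independent Brownian motion.

\begin{proposition}\label{Replace}
There are an absolute constant $c_1\in(0,1/4]$ and a coupling of $U$ with a Brownian motion $U'$ such that the following holds outside an event of probability $e^{-L}$. If $|U(x)|\le c_1x$ for all $x\ge2N$, then
\begin{align}
|U(w)-U'(w)|&\le Cw\int_w^\infty\Big(1+\frac{U(x)^2}x\Big)\frac{dx}{x^3}&&\text{for }w\ge2N,\label{Far}\\
|U(w)-U'(w)|&\le C+|U(2N)-U'(2N)|&&\text{for }w\le2N.\label{Near}
\end{align}
\end{proposition}

The proof is based on two lemmas. Put $F(f)=e^{-f(N)^2/(2N)}$, and let $P_s'$ and $Q'$ be the probability measures proportional to $FP_{J,s}$ and $FQ_J$.

\begin{lemma}\label{Bridge}
For $|s|\le1$ the measures $P'_s$ and $Q'$ can be coupled within distance $C$ outside an event of probability $e^{-L}$.
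\end{lemma}

\begin{lemma}\label{Score}
For $x\ge2N$ let $e^{g_x}$ be the density of $U(x)$ with respect to $N(0,x)$. If $c_1$ is small enough, then $|g_x'(y)|\le C(1+y^2/x)/x^2$ for $|y|\le c_1x$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{Replace} based on Lemmas \ref{Bridge} and \ref{Score}]
Put $Y(r)=rU(1/r)$ for $r\le r_0=1/(2N)$. By time inversion, the law of $Y$ has density $\exp(g_{2N}(Y(r_0)/r_0))$ with respect to Wiener measure. Apply Lemma \ref{Foll} and invert time again. This shows that
$$
U'(w)=U(w)-w\int_w^\infty g_x'(U(x))\frac{dx}x,\qquad w\ge2N,
$$
is distributed as a Brownian motion restricted to $[2N,\infty)$. Lemma \ref{Score} gives \eqref{Far}.

Now condition on the restriction of $U$ to $[2N,\infty)$, and write $U(2N)=2Ns$. By Bayes' formula, the path $U(w)-sw$ on $[0,2N]$ is obtained as follows. Take a path with law $P'_s$, join its endpoint linearly to zero at time $2N$, and add independent Brownian bridges on the cells and on $[N,2N]$. The same operation applied to $Q'$ produces a Brownian bridge $\beta$ on $[0,2N]$. We use the same bridges for both paths. We couple $P_s'$ and $Q'$ by Lemma \ref{Bridge} when $|s|\le1$, and independently otherwise. The couplings can be chosen measurably in $s$, by applying \cite[Corollary 5.22]{Vil} to a continuous cost between $\bbI(\|f-g\|>C+1)$ and $\bbI(\|f-g\|>C)$. The conditional law of $\beta$ does not depend on the conditioning. Hence setting $U'(w)=\beta(w)+wU'(2N)/(2N)$ for $w\le2N$ extends $U'$ to a Brownian motion, and \eqref{Near} holds.
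\end{proof}

\begin{proof}[Proof of Lemma \ref{Bridge}]
Let $D=D_{1001}$ and $F_\pm(f)=F(f)e^{\pm D|f(N)|/N}$. Then $F^D\le F_+$ and $(F_-)^D\le e^{D^2/N}F$. Since $\hat E(J,s)=0$, Proposition \ref{Prop} and \eqref{Layer} give
$$
\int_AF\,dP_{J,s}\le e^{C/N}\int_{A^D}F_+\,dQ_J+\eta,\qquad\int_AF_-\,dQ_J\le e^{C/N}\int_{A^D}F\,dP_{J,s}+\eta.
$$
The measure $Q'$ is centered Gaussian, with variance at most $N$ at each time. The measures $F_\pm Q_J$ have total mass $2^{-1/2}\exp(O(N^{-1/2}))$. By Lemma \ref{Lip}, after normalization they can be coupled with $Q'$ within distance $D$. Taking $A=\cX_J$ above shows that the mass of $FP_{J,s}$ has the same form. Thus, with $\theta=C/\sqrt N$ and for all $A$,
$$
P_s'(A)\le e^\theta Q'(A^{3D})+\eta,\qquad Q'(A)\le e^\theta P_s'(A^{3D})+\eta.
$$
Put $r=4\theta\sqrt N$, which is an absolute constant. If $Q'(A^{3D})\le1/2$, then Lemma \ref{Iso}(i) gives $P'_s(A)\le Q'(A^{3D+r})+\eta$. Otherwise the complement $G$ of $A^{3D+r}$ satisfies $Q'(G)\le1/2$, and
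$$
Q'(G)\le e^{-\theta}Q'(G^r)\le P_s'(G^{3D+r})+\eta\le1-P_s'(A)+\eta,
$$
which is the same inequality. Theorem \ref{Str} completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{Score}]
The function $h(z)=e^{-Nz^2/2}\bbE e^{zU(N)}$ is entire. Since $U(N)=\sum_JX_j$ has mean zero and variance exactly $N$, Lemma \ref{Exc}(iii) gives $|h(z)-1|\le C|z|^3$ for complex $|z|\le1$. Hence $|h'(z)|\le C|z|^2$ for $|z|\le1/2$. For $|\operatorname{Re}z|\le1$ we also have $|h(z)|\le Ce^{N(\operatorname{Im}z)^2/2}$. As $N\le x/2$, Cauchy's estimate on discs of radius $1/100$ gives
$$
|h(z)|+|h'(z)|\le Ce^{0.3x(\operatorname{Im}z)^2}\qquad\text{for }|\operatorname{Re}z|\le1/4\le|\operatorname{Im}z|.
$$
The Laplace transform of $U(x)$ is $h(z)e^{xz^2/2}$. Inverting it along the line $\operatorname{Re}z=y/x$ gives
$$
e^{g_x(y)}=\bbE h\big(y/x+iZ/\sqrt x\big),
$$
where $Z$ is standard normal. The event $|Z|\ge\sqrt x/4$ contributes $O(e^{-cx})$ to this expectation, and also to the one with $h'$ in place of $h$. So for $|y|\le c_1x$ with $c_1$ small, we have $e^{g_x(y)}\ge1/2$ and $|(e^{g_x})'(y)|\le Cx^{-1}(y^2/x^2+1/x)$.
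\end{proof}

\subsection{Summing the errors}
Let $(a_{i-1},a_i]$, $1\le i\le p$, be the windows, and let $N_i$ be their lengths. We take $c_0=c_1^2/10$, so that $p\le e^{c_0L}$ and $a_p\le e^L$. Let $H_i$ be a process distributed as $\tilde S$ on $[0,a_i]$ followed by an independent Brownian motion. Put
$$
U_i(w)=H_i(a_{i-1}+w)-H_i(a_{i-1}).
$$
Proposition \ref{Replace}, applied to $U_i$ independently of the past, couples $H_i$ with $H_{i-1}$ so that they agree on $[0,a_{i-1}]$. We glue these couplings on one probability space. Then $B=H_0$ is a Brownian motion and $H_p$ extends $\tilde S$.

For $|z|\le1$ the process $\exp(zU_i(x)-z^2x/2)$, $x\ge N_i$, is a martingale with mean $h(z)\le C$. Doob's inequality on dyadic intervals shows that, with probability at least $1-Ce^{-c_1^2L/4}$,
\begin{equation}\label{Good}
U_i(x)^2\le x(c_1^2L+\ln x)\le c_1^2x^2\qquad\text{for all }x\ge2N_i.
\end{equation}
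From now on we assume that \eqref{Far}, \eqref{Near} and \eqref{Good} hold for all $i$.

Fix $t\ge0$ and put $w_i=t-a_{i-1}$. At most two indices satisfy $0\le w_i<2L$, and at most three satisfy $0\le w_i<2N_i$. For these, $|H_i(t)-H_{i-1}(t)|\le C$. Let $\sum'$ denote the sum over the $i$ with $w_i\ge2N_i$. For such $i$ we have $|H_i(t)-H_{i-1}(t)|\le C(L+\ln w_i)/w_i$. The $w_i$ are $L$-separated and $\ln p\le L$, so we get the rough bound $\|H_i-B\|\le CL$ for all $i$. In particular,
$$
U_i(x)^2\le2\big(B(a_{i-1}+x)-B(a_{i-1})\big)^2+CL^2.
$$

We insert this back into \eqref{Far}. Let $t\in[a_{j-1},a_j]$, and let $\omega_j(x)$ be the oscillation of $B$ on $[a_j-2x,a_j+2x]\cap[0,\infty)$. If $x\ge w_i\ge2N_i$, this interval contains $[a_{i-1},a_{i-1}+x]$. Therefore
$$
|\tilde S(t)-B(t)|\le C+C{\sum}'\Big(\frac1{w_i}+\frac{L^2}{w_i^2}+w_i\int_{w_i}^\infty\frac{\omega_j(x)^2}{x^4}\,dx\Big)\le C+\frac CL\,\Omega_j(B)^2,
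$$
where
$$
\Omega_j(B)^2=\int_L^\infty\frac{\omega_j(x)^2}{x^2}\min\Big(1,\frac{a_p^2}{x^2}\Big)dx.
$$
Here we used that the $w_i$ in $\sum'$ which do not exceed $x$ add up to at most $C\min(x,a_p)^2/L$.

The functional $\Omega_j$ is a seminorm on paths, and $\bbE\,\Omega_j(B)^2\le C\ln a_p\le CL$. By Hardy's inequality, $\Omega_j(\phi)\le C\|\phi'\|_2$ for absolutely continuous $\phi$. Gaussian concentration thus gives $\bbP(\Omega_j(B)^2>CL)\le e^{-L}$. Adding up all the exceptional probabilities, we find that $\|S-B\|\le C_0$ on $[0,a_p]$ outside an event of probability
$$
Cp\big(e^{-c_1^2L/4}+L^2e^{-L}\big)\le e^{-c_0L}.
$$
This completes the proof of Theorem \ref{Core}, and hence of Theorem \ref{MainThm}.\qed

\section{Additional results: proofs}

\begin{proof}[Proof of Corollary \ref{Standard}]
Take $a=\ve$ and write $l=\ln(1/\ve)$. By \eqref{Lind}, $\sum|\bbE\bar\xi_j|\le\ve/l$ and $0\le s_k-t_k\le2\ve^2/l$. Let $\vartheta$ be the piecewise linear map with $\vartheta(0)=0$ and $\vartheta(s_k)=t_k$. Outside an event of probability $2\ve$ we have $\|W\circ\vartheta-W_n\|\le2\ve$ and $\|B\circ\vartheta-B\|\le C\ve$. Hence $\dl(W,B)\le C\ve$, and by \eqref{Two} we get $d_P(W_n,B)\le d_P(W,B)+C\ve\le C'\ve$.
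\end{proof}

\begin{proof}[Proof of Corollary \ref{IID}]
Let $\delta$ be the right hand side. Its first and last terms are at most $2d_P(W_n,B)$. Since $W_n(1/(2n))=0$, we have $\bbP(|B(1/(2n))|>\ve)\le\ve$ for every $\ve>d_P(W_n,B)$, and this bounds the middle term. For the converse we may assume that $\delta$ is small. Take $a=\delta$, so that $t_k=vk/n$ with $v\le1$.

The sum $\sum\bar\xi_j$ is within $2\delta$ of $N(0,1)$ in the L\'evy metric, so $v\ge1/2$. By the Berry--Esseen theorem it is also within $C\delta$ of $N(n\bbE\bar\xi_1,v)$. Therefore $n|\bbE\bar\xi_1|+(1-v)\le C\delta$. It follows that $|W(vt)-W_n(t)|\le C\delta$ for all $t\le1$, and that
$$
d_L(\zeta_1+\dots+\zeta_k,B(t_k))<\ve\qquad\text{for all }k,
$$
where $\ve$ is a large constant multiple of $\delta$. Note that $l=\ln(1/\ve)\le\ln n\le\ve^2n$.

For $0<\ve|s|\le cl$ apply Lemma \ref{LevyLap} to $s\zeta_1,\dots,s\zeta_k$, with $k=\min(n,\lfloor cln/s^2\rfloor)\ge1$. This gives
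$$
\Big|\ln\bbE e^{s\zeta_1}-\frac{vs^2}{2n}\Big|\le\frac Cn\big(\ve|s|+\sqrt\ve\big)\Big(1+\frac{s^2}l\Big).
$$
If $\|\la\|_2^2\le cl$ and $\ve T(\la)\le cl$, then $\frac vn\sum\la(t_j)^2$ differs from $\|\la\|_2^2$ by at most $T(\la)^2/n\le\ve T(\la)$. Summing over $j$, we get $|R(\la)|\le C(\ve T(\la)+\sqrt\ve)$. By Lemma \ref{Split} and \eqref{Two}, $d_P(W,B)\le C\delta$.

It remains to check that $d_P(\sqrt vB,B)\le C\gamma$ on $[0,1]$, where $\gamma=1-\sqrt v$. In the L\'evy--Ciesielski expansion of $B$, replace each coefficient $Z$ of generation $k$ by $Z-\gamma\operatorname{sgn}(Z)\min(|Z|,2^{k/4})$. The path moves by at most $C\gamma\sum_k2^{-k/4}$. The new coefficient has the same density as $\sqrt vZ$ on $|x|<\sqrt v\,2^{k/4}$. Comparing the densities outside this interval shows that the two laws are within $C\gamma\exp(-2^{k/2}/4)$ in total variation. These bounds sum to at most $C\gamma$ over all the coefficients.
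\end{proof}

\section{Appendix: couplings and Gaussian measures}

\begin{theorem}[Strassen \cite{Str}]\label{Str}
Let $P_1,P_2$ be probability measures on a complete separable metric space. If $P_1(A)\le P_2(A^D)+\delta$ for all closed $A$, then they have a coupling under which the distance exceeds $D$ with probability at most $\delta$.
\end{theorem}

The following is the case of bounded summands in Sakhanenko's theorem \cite{Sak84}; see also \cite[Theorem 1]{Zai}.

\begin{theorem}\label{Sakh}
Let $Z_j$ be independent and centered, with $|Z_j|\le b$, and let $v_k=\sum_{j\le k}\bbE Z_j^2$. There is a coupling with a Brownian motion $\beta$ such that
$$
\bbE\exp\Big(\frac cb\max_{k\le n}\Big|\sum_{j\le k}Z_j-\beta(v_k)\Big|\Big)\le1+\frac{\sqrt{v_n}}b.
$$
\end{theorem}

\begin{lemma}\label{Iso}
Let $\gamma$ be a centered Gaussian measure on $\cX_J$ with variance at most $v$ at each time.

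(i) If $\gamma(A)\le1/2$ and $0<r\le\sqrt v$, then $\gamma(A^r)\ge e^{r/(4\sqrt v)}\gamma(A)$.

(ii) If $\gamma(A)\le e^{-h}$ and $h\ge4\max(1,1/v)$, then $\gamma(A^1)\ge e^{\sqrt{h/v}/2}\gamma(A)$.
\end{lemma}

\begin{proof}
Let $\Phi$ be the standard normal distribution function, and write $\gamma(A)=\Phi(-z)$. The Gaussian isoperimetric inequality of Borell \cite{Borell} and Sudakov--Tsirelson (see \cite{LT}) gives $\gamma(A^r)\ge\Phi(-z+r/\sqrt v)$. Now use that $(\ln\Phi)'(-x)\ge\max(x,1/4)$ for $x\ge-1$, and that $z\ge\sqrt h$ in case (ii).
\end{proof}

By Gaussian concentration we mean the bound $\bbE e^{g-\bbE g}\le e^{\kappa^2/2}$ for a function $g$ which is $\kappa$-Lipschitz in the Cameron--Martin norm, and the resulting tail bound. The next statement is Girsanov's theorem in the form used by F\"ollmer \cite{Fol}; see also \cite{Leh}.

\begin{lemma}\label{Foll}
Let $\beta$ be a Brownian motion on $[0,r_0]$ with values in a finite dimensional space and with a nondegenerate covariance $\Sigma$. Suppose that the law of $Y$ has density $\phi(Y(r_0))$ with respect to that of $\beta$, where $\phi$ is positive, continuous and of at most exponential growth. Then $\phi_r(y)=\bbE\phi(y+\beta(r_0-r))$ is the density of $Y(r)$ with respect to the law of $\beta(r)$, and the process
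$$
Y(r)-\int_0^r\Sigma\nabla\ln\phi_x(Y(x))\,dx
$$
has the law of $\beta$.
\end{lemma}

The following consequence is known; see \cite{KMP} for more general statements.

\begin{lemma}\label{Lip}
Let $\gamma=N(0,\Sigma)$ on a finite dimensional normed space, and let $g$ be a Lipschitz function with $\|\Sigma\nabla g\|\le r$ almost everywhere. Then $\gamma$ and the probability measure proportional to $e^g\gamma$ can be coupled within distance $r$ almost surely.
\end{lemma}

\begin{proof}
Apply Lemma \ref{Foll} with $r_0=1$ and $\phi$ proportional to $e^g$. The drift is a weighted average of values of $\Sigma\nabla g$.
\end{proof}

Finally, we record a standard small ball estimate.

\begin{lemma}\label{Ball}
Let $Z_j$ be independent and centered, with $|Z_j|\le2$ and $\bbE Z_j^2\le1$. Then all their partial sums lie in $(-20,20)$ with probability at least $\exp(-\sum\bbE Z_j^2)$.
\end{lemma}

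\begin{proof}
Let $\phi(x)=(400-x^2)_+^2$. It is convex on each of the half-lines $|x|\ge12$, so $\bbE\phi(x+Z_j)\ge\phi(x)$ for $|x|\ge14$. For $|x|<14$ we have $\phi(x)\ge40000$, and $\phi''\ge-1600$ everywhere. Hence $\bbE\phi(x+Z_j)\ge\exp(-\bbE Z_j^2)\phi(x)$ for all $x$. Iterate this for the walk killed on leaving $(-20,20)$, and use $\phi\le\phi(0)$.
\end{proof}

\end{document}
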